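\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
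\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\spn}{span}

\title{Planted matchings in three and more dimensions:\\ Phase transition and Gaussian limit of the posterior flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fan, Wee and Yang studied the posterior law of an unknown matching between $n$ random points in $\R^d$ and their noisy copies, when the noise is comparable to the spacing of the points. They treated $d=1$ and asked whether the long-range correlations of the posterior have a phase transition in higher dimensions. We prove that for exact matching they do in every dimension $d\ge3$, and we identify the high-noise phase. At low noise, correlations decay exponentially. At every fixed and sufficiently high noise level, the flow of the matching converges, conditionally on the data, to a divergence-free Gaussian field with dipolar correlations. Its variance is given by a variational formula. In this phase, an algorithm that sees a neighborhood of about $k$ points approximates posterior means with root mean squared error at least of order $k^{-1/2}$. We also determine the Fisher information about a velocity field that is lost by not knowing the matching. Dimension two and a bounded range of intermediate noise levels remain open.
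\end{abstract}

\tableofcontents

\section{Introduction}

Two snapshots of a cloud of identical particles do not show which particle went where. Inferring this correspondence is the basic step of particle tracking \cite{CKKVZ}, and it also arises in aligning images and databases. When the particles move as far as their typical spacing, each has several plausible partners. The natural object of study is then the posterior law over matchings.

Fan, Wee and Yang \cite{FWY} analyzed this posterior in dimension one. They showed that its marginals have an infinite-volume limit and can be computed locally, after a global sorting step if all points are observed. The obstruction to decay of correlations in their analysis is a conserved integer, the \emph{flow} of the matching across a cut. For $d\ge2$ they asked, among other things, whether the long-range correlations of the posterior undergo phase transitions.

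In higher dimensions the flow is a vector field. The data determine its divergence, since each point of the first snapshot is a unit source and each point of the second is a unit sink. Whether they also determine its divergence-free part at large scales is much less clear. This leads to two questions:
\begin{enumerate}
\item Is there a noise level beyond which posterior correlations are no longer summable?
\item If so, what is the posterior law of the flow at large scales, and how does it limit computation and estimation?
\end{enumerate}
We answer both for $d\ge3$, in the exact matching model of \cite{FWY} with uniformly distributed points.

\subsection{Summary of results}

\paragraph{Phase transition.}
Let $\lambda$ be the density of points in units where the noise has size one, so that large $\lambda$ means high noise. We define a \emph{stiffness} $\kappa(\lambda)$ as the least error variance, per unit volume, with which local statistics of the data can estimate the total displacement of the particles. It vanishes below a critical value $\lambda_c\in(0,\infty)$ and is positive above it. For small $\lambda$, posterior correlations at distance $r$ are exponentially small. For large $\lambda$ their average is at least of order $r^{-d}$, up to distances comparable to the size of the system (Theorem \ref{thm:transition}).

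\paragraph{Gaussian limit.}
Our main result, Theorem \ref{thm:gauss}, describes the high-noise phase. For every fixed large $\lambda$, the posterior law of the centered flow converges to $\sqrt{\kappa(\lambda)}$ times the divergence-free part of vector white noise. The convergence is conditional on the data, and holds at the macroscopic scale and at all mesoscopic scales.

\paragraph{Consequences for inference.}
At high noise, the mean squared error of any algorithm of radius $r$ for posterior means is at least $cr^{-d}$ (Corollary \ref{cor:local}). Below $\lambda_c$, unlabeled snapshots carry asymptotically as much Fisher information about a smooth velocity field as labeled ones. At high noise this remains true for gradient fields, while for incompressible fields a positive fraction is lost. That fraction tends to one as $\lambda\to\infty$ (Corollary \ref{cor:fisher}).

\medskip
Two cases are not settled here:
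\begin{itemize}
\item For $d=2$ we do not prove that there is a high-noise phase. One expects a transition of Kosterlitz--Thouless type.
\item For $d\ge3$ the Gaussian limit is proved above a finite value $\lambda_+\ge\lambda_c$. On $[\lambda_c,\lambda_+]$ we obtain only the upper bound on the variance.
\end{itemize}

\subsection{Related work}

\paragraph{Inference of planted matchings.}
Recovery thresholds for geometric planted matchings were studied in \cite{KNW,SO}, and in high dimensions and with several views in \cite{WYFM}. For independent edge weights, sharp transitions are known \cite{MMX,DWXY}. Our low-noise estimates adapt the first-moment bound used there. Fluctuations of posterior means for noise of macroscopic size are studied in \cite{HLP}. Inference of flow parameters from two snapshots was proposed in \cite{CKKVZ}. A related problem of inferring winding numbers appears in the physics literature in \cite{Hauser}.

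\paragraph{Dimers and the Coulomb phase.}
The posterior is a dimer model on a random weighted bipartite graph. Huse, Krauth, Moessner and Sondhi \cite{HKMS} predicted that dimers on $\Z^3$ are described at large scales by a divergence-free Gaussian field, a behavior known as a Coulomb phase. Theorem \ref{thm:gauss} establishes this behavior for the planted model. Planar Gaussian limits were proved in \cite{Kenyon,GMT}, starting from an exact solution. Results on $\Z^d$ for $d\ge3$ include monomer long-range order and macroscopic loops, obtained by reflection positivity \cite{Taggi,QT,KTW}, and a large deviation principle for the flow when $d=3$ \cite{CSW}. Our stiffness is an analogue of the superfluid density in the winding-number formula of \cite{PC}.

\paragraph{Unpredictable paths and other tools.}
The closest earlier result is due to Peres and Sly \cite{PS}. They showed that in $d\ge3$ the deletion of one point from a Gaussian perturbed lattice cannot be detected with certainty if the noise is large. Following \cite{ACHZ}, they hide a modification along a random path with exponential intersection tails \cite{BPP,HM}. Such paths also give long-range order in group synchronization \cite{AMMSS,GS}. We use this idea, with a continuum variant of the construction in \cite{HM}, to show that $\kappa>0$.

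That method alone bounds the variance only up to a constant factor. The exact variance and the Gaussian law rest on a classification of the additive statistics that are invariant under rematching (Proposition \ref{prop:class}), which is the main new step. Its role is modeled on that of Varadhan's theorem on closed forms for non-gradient particle systems \cite{Varadhan}, though the proof is different. The switching of alternating paths between two matchings is classical; see for example \cite{vdB}.

\section{Main results}

\subsection{Model}

Throughout, $d\ge3$ and the noise density satisfies the following condition.

\begin{assumption}\label{ass}
$q(x)=e^{-V(|x|)}$ is a probability density on $\R^d$, where $V:[0,\infty)\to\R$ is non-decreasing, $\liminf_{r\to\infty}V(r)/r>0$, and $V(r+1)/V(r)\to1$ as $r\to\infty$.
\end{assumption}

This includes Gaussian noise and $q\propto e^{-|x|^p}$ for all $p\ge1$. Put $\sigma^2=\int x_1^2q(x)\ud x$.

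\paragraph{Exact matching model.}
Fix $\lambda>0$, and let $L=(n/\lambda)^{1/d}$ and $Q_n=[-L/2,L/2]^d$. Draw $n$ independent pairs $(x,y)\in Q_n\times Q_n$ with density proportional to $q(y-x)$. We observe the first coordinates $X=(X_i)$ and the second coordinates $Y=(Y_i)$, each in uniformly random order. The true matching $\pi^*$ has posterior law
\[
P(\pi\mid X,Y)\ \propto\ \prod_{i=1}^n q(Y_{\pi(i)}-X_i).
\]
After division by $L$, this is the exact matching model of \cite{FWY} with uniform density and noise scale $(\lambda/n)^{1/d}$. Expectations and covariances given $(X,Y)$ refer to this posterior.

\paragraph{The flow.}
For a scale $R=R_n\to\infty$, a center $a_n\in Q_n$, and $v\in C_c^\infty(\Omega;\R^d)$, define
\[
\sJ_n(v)=R^{-d/2}\sum_{i=1}^n v\Big(\frac{X_i-a_n}{R}\Big)\cdot(Y_{\pi(i)}-X_i).
\]
There are two regimes. In the \emph{macroscopic} regime, $R=L$, $a_n=0$ and $\Omega=(-\frac12,\frac12)^d$. In the \emph{mesoscopic} regime, $\dist(a_n,\partial Q_n)/R\to\infty$ and $\Omega=\R^d$.

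In both cases the curl-free fields in $L^2(\Omega;\R^d)$ form the closure of $\{\nabla u|_\Omega:u\in C_c^\infty(\R^d)\}$. Let $\cP$ be the orthogonal projection onto their orthogonal complement. This is the Leray projection onto divergence-free fields with no flux through $\partial\Omega$.

\paragraph{The stiffness.}
Let $\omega$ be a Poisson process of pairs $(x,y)\in\R^d\times\R^d$ with intensity $\mu=\lambda q(y-x)\ud x\ud y$. For a ball $B$, let $\cD_B$ consist of the set of first coordinates lying in $B$ and the set of second coordinates lying in $B$. A \emph{local statistic} is a bounded measurable function $f(\omega)$ of $\cD_B$, for some $B$.

\begin{definition}\label{def:kappa}
The \emph{stiffness} is
\[
\kappa(\lambda)=\inf_f\ \lim_{R\to\infty}R^{-d}\Var\bigg(\sum_{(x,y)\in\omega:\,x\in[0,R]^d}(y-x)_1-\int_{[0,R]^d}f(\omega-a)\ud a\bigg),
\]
where the infimum is over local statistics. The limit exists by \eqref{eq:localprofile} below.
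\end{definition}

\subsection{Results for posterior correlations}

For $r\ge1$, define the total correlation of a point with the points at distance about $r$,
\[
\cC_n(r)=\frac1n\,\E\sum_{i,j:\ r<|X_i-X_j|\le3r}\big\|\Cov(Y_{\pi(i)},Y_{\pi(j)}\mid X,Y)\big\|_{\mathrm{op}}.
\]

\begin{theorem}\label{thm:transition}
Let $\lambda_-=(\int\sqrt q)^{-2}$. There is $\lambda_+=\lambda_+(d,q)<\infty$ such that the following hold, with constants $C,c>0$ depending on $d,q,\lambda$.
\begin{enumerate}[(a)]
\item The ratio $\kappa(\lambda)/\lambda$ is non-decreasing. It is zero for $\lambda<\lambda_-$, is positive and continuous for $\lambda>\lambda_+$, and tends to $\sigma^2$ as $\lambda\to\infty$. In particular $\lambda_c:=\inf\{\lambda:\kappa(\lambda)>0\}\in[\lambda_-,\lambda_+]$.
\item If $\lambda<\lambda_-$, then $\cC_n(r)\le Ce^{-cr}$ for all $r\ge1$ and $n\ge C$.
\item If $\lambda>\lambda_+$, then $\cC_n(r)\ge c$ whenever $C\le r\le L/C$.
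\end{enumerate}
\end{theorem}

For standard Gaussian noise, $\lambda_-=(8\pi)^{-d/2}$.

\subsection{Results for the posterior flow}

\subsubsection{Asymptotics of the posterior law}

\begin{theorem}\label{thm:gauss}
Let $\lambda>\lambda_+$ or $\lambda<\lambda_c$. In either regime, for all $v,w\in C_c^\infty(\Omega;\R^d)$,
\begin{align}
\E\Big[e^{\mathrm i(\sJ_n(v)-\E[\sJ_n(v)\mid X,Y])}\,\Big|\,X,Y\Big]&\longrightarrow \exp\Big(-\frac{\kappa(\lambda)}2\|\cP v\|_2^2\Big),\label{eq:clt}\\
\Cov\big(\sJ_n(v),\sJ_n(w)\mid X,Y\big)&\longrightarrow\kappa(\lambda)\langle v,\cP w\rangle,\label{eq:cov}
\end{align}
in $L^1$ over the data as $n\to\infty$. Moreover, for every $\lambda>0$,
\[
\limsup_{n\to\infty}\E\Var(\sJ_n(v)\mid X,Y)\le\kappa(\lambda)\|\cP v\|_2^2.
\]
\end{theorem}

Since $\sJ_n$ is linear, \eqref{eq:clt} gives the joint posterior limit for any finite family of test fields. For $\lambda<\lambda_c$ the limit is zero. For $\Omega=\R^d$ and fields with disjoint supports, the covariance is dipolar:
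\begin{equation}\label{eq:dipole}
\langle v,\cP w\rangle=\iint v(x)^\top\frac{d\,(x-y)(x-y)^\top-|x-y|^2I}{|S^{d-1}|\,|x-y|^{d+2}}\,w(y)\ud x\ud y .
\end{equation}

\subsubsection{Local computation and estimation of a drift}

\begin{corollary}\label{cor:local}
Let $\lambda>\lambda_+$. There are $C,c>0$ such that the following holds for $C\le r\le L/C$. Let $\widehat m_i$ be obtained by applying any measurable rule to $X_i$ and the two unordered sets of observed points within distance $r$ of $X_i$. Then
\[
\frac1n\sum_{i=1}^n\E\big|\widehat m_i-\E[Y_{\pi(i)}\mid X,Y]\big|^2\ge c\,r^{-d}.
\]
\end{corollary}

Next, tilt the density of each pair by $\exp(tL^{-d/2}v(x/L)\cdot(y-x))$, where $v$ is a macroscopic test field. For Gaussian noise this gives a particle at $x$ the drift $t\sigma^2L^{-d/2}v(x/L)$. If the matching is known, the Fisher information for $t$ at $t=0$ tends to $\lambda\sigma^2\|v\|_2^2$.

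\begin{corollary}\label{cor:fisher}
If $\lambda>\lambda_+$ or $\lambda<\lambda_c$, the Fisher information of $(X,Y)$ for $t$ at $t=0$ tends to
\[
\lambda\sigma^2\|v\|_2^2-\kappa(\lambda)\|\cP v\|_2^2.
\]
\end{corollary}

\section{Proof overview for Theorem \ref{thm:gauss}}

We work with the Poisson process $\omega$ and return to fixed $n$ at the end. Spatial sums of local functions of $\omega$ generate a Hilbert space $\cH$, whose squared norm is the variance per unit volume. Let $\cL\subset\cH$ be generated by local statistics of the data. Let $\cI\subset\cH$ consist of the sums that do not change when finitely many points are rematched. The coordinates $J_1,\dots,J_d$ of the total displacement belong to $\cI$, and $\kappa=\dist(J_1,\cL)^2$.

\paragraph{Bounds on the variance.}
The flow along a gradient field is, up to a small error, a function of the data. Estimating the remainder by local statistics gives the upper bound $\kappa\|\cP v\|_2^2$.

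A lower bound requires random variables that correlate with the flow but have posterior mean zero. Take a long random closed chain of points of alternating types, and add to $\omega$ either its odd or its even links. Both choices produce the same data, so the difference of the two likelihood ratios has posterior mean zero. For $d\ge3$ and large $\lambda$, the chain can be made so unpredictable that this difference is, in $L^2$, nearly a sum of local terms.

\paragraph{Classification of invariant sums.}
Local rematchings supply further variables of posterior mean zero. With these, the two bounds meet provided that
\begin{equation}\label{eq:key}
\cI=\cL+\spn(J_1,\dots,J_d).
\end{equation}
In words, total displacement is the only invariant sum that cannot be read locally from the data.

To prove \eqref{eq:key}, we observe only the points in a large ball and draw two posterior samples. They differ along cycles, which do not affect an invariant sum, and along paths that end near the boundary. We close each path by a random chain outside the ball. Invariance converts the effect of switching the path into the effect of switching the chain. A capacity estimate shows that the chains overlap little, and the Efron--Stein inequality then bounds the posterior variance.

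\paragraph{From the variance to the Gaussian law.}
Because the bounds meet, one explicit estimator of the flow is nearly optimal, up to an additive constant, under all exponential tilts by the flow. Hence the tilted posterior mean is asymptotically linear in the tilt. It is the derivative of the posterior cumulant generating function, which is therefore asymptotically quadratic.

\appendix

\section{Preliminaries on the Poisson model}

Constants $C,c>0$ may change from line to line. They may depend on $d,q,\lambda$ and on fixed test functions, unless stated otherwise.

\subsection{Kernels and additive statistics}

Call a pair $e=(x,y)$ an \emph{edge}, with endpoints of types $X$ and $Y$. For a set $\xi$ of edges, $\cD(\xi)$ denotes its two sets of endpoints. For $Q\subset\R^d$ let $\omega_Q=\omega\cap Q^2$. Note that $\cD_B$ includes the points of $B$ whose partners are outside $B$, while $\cD(\omega_B)$ does not.

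Let $\nu=\sum_{k\ge1}\mu^{\otimes k}/k!$, viewed as a measure on nonempty finite sets $\be$ of edges. The \emph{kernel} of $Z\in L^2(\omega)$ is
\[
\widehat Z(\be)=\E D_\be Z,\qquad D_\be Z(\omega)=\sum_{\bff\subset\be}(-1)^{|\be\setminus\bff|}Z(\omega\cup\bff).
\]
We use the Fock space representation and chaos expansion \cite{LP}: the map $Z\mapsto\widehat Z$ is an isometry from the centered variables in $L^2(\omega)$ onto $L^2(\nu)$, and its inverse is given by multiple Poisson integrals. Conditioning on the edges in a set $A$ multiplies the kernel by $\1\{\be\subset A\}$. By inclusion--exclusion, for $\nu$-almost every $\xi$,
\begin{equation}\label{eq:insert}
\E Z(\omega\cup\xi)=\E Z+\sum_{\varnothing\ne\be\subset\xi}\widehat Z(\be).
\end{equation}

Let $o(\be)$ be the barycenter of the $X$-endpoints of $\be$. In the coordinates $(o(\be),\be-o(\be))$ we have $\nu=\mathrm{Leb}\otimes\nu_0$. Put $\cH=L^2(\nu_0)$, and view its elements as translation-invariant functions of $\be$. Writing $\bar g(\be)=\int g(\be+a)\ud a$, we have $\int gh\ud\nu=\langle\bar g,h\rangle$ for $h\in\cH$ whenever the integral converges absolutely.

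If $f\in L^2(\omega)$ depends only on the edges with an endpoint in a ball $B$, put $[f]=\overline{\widehat f\,}$. For fixed $\be$, the function $a\mapsto\widehat f(\be+a)$ is supported on a set of volume at most $2|B|$. By Cauchy--Schwarz,
\begin{equation}\label{eq:periodize}
\|[f]\|^2\le2|B|\Var f.
\end{equation}
For $h\in\cH$ and a ball or cube $Q$, let $H_Q$ be the centered function of $\omega_Q$ with kernel $h\1\{\be\subset Q^2\}$. Then $\E H_Q^2\le|Q|\,\|h\|^2$. Define closed subspaces of $\cH$ by
\begin{align*}
\cL&=\text{the closure of }\{[f]:f\text{ a local statistic}\},\\
\cI&=\{h:H_B\text{ is a function of }\cD(\omega_B)\text{ for every ball }B\}.
\end{align*}
If $h\in\cI$, then $H_Q$ is a function of $\cD(\omega_Q)$ for cubes too, by integrating out the other edges of a larger ball.

Call a bounded function $f$ of $\omega_B$ \emph{locally null} if $\E[f\mid\cD(\omega_B)]=0$. This property does not depend on $\lambda$. Since $\langle[f],h\rangle=\E[fH_B]$, the space $\cI^\perp$ is the closed span of the $[f]$ with $f$ locally null.

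Let $J_i(\be)=(y-x)_i$ if $\be=\{(x,y)\}$, and $J_i(\be)=0$ if $|\be|\ge2$. Then $J_i\in\cI$ and $\|J_i\|^2=\lambda\sigma^2$. We write $\Pi$ for orthogonal projections in $\cH$ and set $K_i=J_i-\Pi_\cL J_i$.

\begin{lemma}\label{lem:criterion}
If $h\in\cH$ and $\E\Var(H_B\mid\cD_B)=o(|B|)$ along a sequence of balls with radii tending to infinity, then $h\in\cL$.
\end{lemma}
\begin{proof}
We have $[H_B](\be)=h(\be)\,|\{a:\be+a\subset B^2\}|$, so $[H_B]/|B|\to h$ by dominated convergence. Let $f=\E[H_B\mid\cD_B]$. By truncation and \eqref{eq:periodize}, $[f]\in\cL$. Also by \eqref{eq:periodize}, $\|[H_B]-[f]\|=o(|B|)$.
\end{proof}

\subsection{Profiles}

Fix one of the two regimes and put $Q=Q_n-a_n$. The \emph{Poisson model} has edges $\omega_Q$ and data $\cD=\cD(\omega_Q)$, and $\sJ_n(v)$ denotes the flow of $\omega_Q$. Statements about this model use only the geometry of $Q$ and $R$, so they apply to any fixed intensity on the same cubes.

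For $g\in L^2(\Omega;\cH)$, extended by zero, let $g^R(\be)=R^{-d/2}g(o(\be)/R)(\be)$. The map $g\mapsto g^R$ is an isometry into $L^2(\nu)$. A sequence $Z_n\in L^2(\omega)$ has \emph{profile} $g$ if $\|\widehat Z_n-g^R\|_{L^2(\nu)}\to0$. Covariances of such sequences converge to inner products of profiles. By dominated convergence, $\E[Z_n\mid\omega_Q]$ has the same profile as $Z_n$. The flow $\sJ_n(v)$ has profile $v\cdot J=\sum_iv_iJ_i$.

Let $\cM$ be the set of profiles of sequences of functions of $\cD$. Let $\cN$ be the set of profiles of sequences with $\E[Z_n\mid\cD]=0$. These are orthogonal subspaces of $L^2(\Omega;\cH)$, and a diagonal argument shows that they are closed.

\begin{lemma}\label{lem:profiles}
We have $L^2(\Omega;\cL)\subset\cM$, $L^2(\Omega;\cI^\perp)\subset\cN$, and $\cL\subset\cI$. Moreover $\langle K_i,K_j\rangle=\kappa\delta_{ij}$, and
\[
v\cdot J-\cP v\cdot K\in\cM .
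\]
In particular, $\limsup\E\Var(\sJ_n(v)\mid\cD)\le\kappa\|\cP v\|_2^2$.
\end{lemma}
\begin{proof}
Let $\psi$ be bounded with compact support, let $f$ be as in \eqref{eq:periodize}, and set
\begin{equation}\label{eq:localsum}
Z_n=R^{-d/2}\int\psi(a/R)f(\omega-a)\ud a .
\end{equation}
The argument for \eqref{eq:periodize} and dominated convergence give
\begin{equation}\label{eq:localprofile}
\|\widehat Z_n-(\psi[f])^R\|_{L^2(\nu)}^2\le2|B|\int\widehat f(\be)^2\,\|\psi-\psi(\cdot+o(\be)/R)\|_2^2\ud\nu\longrightarrow0 .
\end{equation}
Take $\psi\in C_c(\Omega)$. If $f$ is a local statistic, then $\E[Z_n\mid\omega_Q]$ is a function of $\cD$. If $f$ is locally null and $B+a\subset Q$, then $f(\omega-a)$ has mean zero given $\cD(\omega_{B+a})$ and all remaining edges, hence also given $\cD$. This proves the first two inclusions. The third follows from $\cM\perp\cN$.

With $\psi=\1_{[0,1]^d}$ and $\Omega=\R^d$, \eqref{eq:localprofile} shows that the limit in Definition \ref{def:kappa} is $\|J_1-[f]\|^2$. Thus $\kappa=\|K_1\|^2$, and rotation invariance gives $\langle K_i,K_j\rangle=\kappa\delta_{ij}$.

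For $u\in C_c^\infty(\R^d)$, the variable
\begin{equation}\label{eq:gradsum}
R^{1-d/2}\sum_{(x,y)\in\omega_Q}\big(u(y/R)-u(x/R)\big)
\end{equation}
is a function of $\cD$. It has profile $\nabla u\cdot J$ by Taylor's formula. Hence both terms of
\[
v\cdot J-\cP v\cdot K=(v-\cP v)\cdot J+\cP v\cdot\Pi_\cL J
\]
belong to $\cM$.
\end{proof}

\begin{lemma}\label{lem:monotone}
The ratio $\kappa(\lambda)/\lambda$ is non-decreasing, and $\kappa$ is upper semicontinuous.
\end{lemma}
\begin{proof}
Subscripts indicate the intensity. For $\lambda'<\lambda$ we have $\|h\|_{\lambda'}^2\le(\lambda'/\lambda)\|h\|_\lambda^2$. Averaging a local statistic over an added independent process of intensity $\lambda-\lambda'$ gives a local statistic, whose kernel at $\lambda'$ is the original kernel at $\lambda$. So $\cL_\lambda\subset\cL_{\lambda'}$, and the first claim follows.

Identify $\cH_\lambda$ with $\cH_1$ through multiplication by $\lambda^{|\be|/2}$. Let $f$ be a bounded function of the edges with an endpoint in $B$, a set of finite intensity. Its kernel is pointwise continuous in $\lambda$ and bounded by $2^{|\be|}\|f\|_\infty$. By dominated convergence and the bound behind \eqref{eq:periodize}, $\lambda\mapsto[f]$ is norm continuous. So $\kappa$ is an infimum of continuous functions.
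\end{proof}

\subsection{Two posterior samples in a ball}\label{sec:replicas}

Call a point of $\cD_B$ a \emph{monomer} if it is not covered by $\omega_B$. The monomers of the two types form independent Poisson processes on $B$, independent of $\omega_B$, each with intensity
\[
m(x)=\lambda\int_{B^c}q(y-x)\ud y.
\]
Given $\cD_B$, therefore, $\omega_B$ is a random partial matching, with weight $\lambda q(y-x)$ for each edge and $m(x)$ for each monomer.

Let $M,M'$ be conditionally independent copies of $\omega_B$ given $\cD_B$, and let $\cU$ be the $\sigma$-field generated by $\cD_B$, $M\cap M'$ and $M\triangle M'$. The components of $M\triangle M'$ are alternating cycles and paths. Exchanging $M$ and $M'$ on one component preserves the product of their weights. So given $\cU$, the components choose their two possible states independently and uniformly.

We write $\gamma$ for a path component, $x_\gamma,x'_\gamma$ for its endpoints, and $M^\gamma=M\triangle\gamma$. For $f:\R^d\to\R$ let $Z_f(M)=\sum_{(x,y)\in M}(f(y)-f(x))$. Switching a cycle leaves $Z_f$ unchanged, and switching $\gamma$ changes it by $\pm(f(x_\gamma)-f(x'_\gamma))$. Hence
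\begin{equation}\label{eq:switch}
\sum_\gamma\big(f(x_\gamma)-f(x'_\gamma)\big)^2=\E\big[(Z_f(M)-Z_f(M'))^2\mid\cU\big].
\end{equation}

\section{Proofs for low noise}

Let $\lambda<\lambda_-$, so that $\beta:=\int\sqrt{\lambda q}<1$. Suppose two configurations on the same set of points have weights $w_1,w_2$. The posterior probability of the second is $w_2/w_1$ times that of the first, so it is at most
\begin{equation}\label{eq:bhat}
\min(1,w_2/w_1)\le\sqrt{w_2/w_1}.
\end{equation}

\begin{lemma}\label{lem:low}
$\kappa(\lambda)=0$.
\end{lemma}
\begin{proof}
Let $B$ have radius $\ell$. Consider a path $z_0,\dots,z_k$ with specified types, whose two states have weights $w_1,w_2$, including their monomers. By the Mecke formula, occurrences of the first state in $M$ have intensity $w_1$. By \eqref{eq:bhat}, those for which $M'$ has the second state have intensity at most
\[
\sqrt{w_1w_2}=\sqrt{m(z_0)m(z_k)}\prod_{j=1}^k\sqrt{\lambda q(z_j-z_{j-1})}.
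\]
Bounding the first factor by $(m(z_0)+m(z_k))/2$ gives
\[
\E\sum_\gamma|x_\gamma-x'_\gamma|^2\le C\sum_{k\ge1}k^2\beta^k\int_Bm\le C\ell^{d-1}.
\]
By \eqref{eq:switch} with $f(x)=x_1$ and Lemma \ref{lem:criterion}, $J_1\in\cL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}(b)]
Given the data, $\pi^*$ and a posterior sample $\pi$ are independent and have the same law. With $\Delta_i=Y_{\pi^*(i)}-Y_{\pi(i)}$, the covariance in $\cC_n(r)$ equals $\frac12\E[\Delta_i\Delta_j^\top\mid X,Y]$. By switching, the only contribution comes from the event that $X_i$ and $X_j$ lie on a common alternating cycle. Writing $|\chi|$ for the Euclidean length of a cycle $\chi$, we get, for any $\eps>0$,
\[
n\,\cC_n(r)\le\E\sum_\chi|\chi|^2\1\{|\chi|>r\}\le C_\eps e^{-\eps r/2}\,\E\sum_\chi e^{\eps|\chi|}.
\]
Ordered $k$-tuples of true pairs have intensity at most $\lambda_n^k\prod_j q(y_j-x_j)$, where $\lambda_n=n/\iint_{Q_n^2}q(y-x)\to\lambda$. Apply \eqref{eq:bhat}, and bound the factor for one of the $2k$ edges by its supremum. For small $\eps$ and large $n$ this gives
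\[
\E\sum_\chi e^{\eps|\chi|}\le CL^d\sum_{k\ge2}\lambda_n^k\Big(\int\sqrt{q(x)}\,e^{\eps|x|}\ud x\Big)^{2k-1}\le Cn.\qedhere
\]
\end{proof}

\section{Proofs for high noise}

\subsection{Random chains}

A \emph{track} is a continuous piecewise linear map $\Gamma:[0,T]\to\R^d$, where $T\ge2$ is an integer, with at most seven pieces and with speeds in $[\frac13,2]$. It may be random, with $T$ fixed.

Independently of $\Gamma$ and of one another, let $U_j$ be uniform on $[0,1]$, and let $\zeta_{j,k}$ and $u_t$ be uniform on the unit ball. Define
\begin{equation}\label{eq:wiggle}
W(t)=\frac1{2000}\sum_{j\ge0}\sum_{k\in\Z}2^{3j/4}\,\zeta_{j,k}\,\big(1-|2^{-j}t-k-U_j|\big)_+,
\end{equation}
keeping only the terms supported in $[0,T]$. Level $j$ has Lipschitz constant at most $2^{-j/4}/1000$. Thus $W$ is $\frac1{100}$-Lipschitz, $W(0)=W(T)=0$, and $|W|\le CT^{3/4}$.

The \emph{chain} along $\Gamma$ has skeleton $\eta=\Gamma+W$ and vertices $z_t=\eta(t)+u_t$, $t=0,\dots,T$, of alternating types. \emph{Link} $t$ is the edge with endpoints $z_{t-1},z_t$; its length is less than $5$. The links form two \emph{classes}: $\xi^+$, for which $z_{t-1}$ has type $X$, and $\xi^-$. For a \emph{closed} chain we require $\Gamma(T)=\Gamma(0)$ and $T$ even, and we set $u_T=u_0$.

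On each piece, $\eta$ advances in a fixed direction at speed at least $\frac13-\frac1{100}$. Hence
\begin{equation}\label{eq:growth}
\text{every ball of radius }r\ge1\text{ contains at most }Cr\text{ vertices.}
\end{equation}

The \emph{correlation function} $\rho$ of a class $\xi$ is defined by $\E\sum_{\varnothing\ne\be\subset\xi}g(\be)=\int g\rho\ud\nu$. Given $\eta$, the links of one class are independent. Link $t$ has a density $p_t\le C/\lambda$ with respect to $\mu$, where $C=C(d,q)$. Therefore
\begin{equation}\label{eq:rho}
\rho(\be)=\E\sum_\iota\prod_{e\in\be}p_{\iota(e)}(e),
\end{equation}
where $\iota$ ranges over injections from $\be$ to the indices of the class.

For an integer $D\ge1$, let $\cE_D$ be the family of sets $\be$ with at most $D$ edges whose endpoints form a set of diameter at most $5D^2$. It has finite $\nu_0$-measure.

\subsubsection{Intersections}

\begin{lemma}\label{lem:intersect}
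There is $\lambda_+(d,q)<\infty$ such that the following holds for $\lambda\ge\lambda_+$. Let $\xi,\xi'$ be classes of two independent chains, with correlation functions $\rho,\rho'$, and let $\eta$ and $T$ refer to the first chain. For a set $A$ of edges, let $I_t$ indicate that $\eta(t)$ is within distance $1$ of an endpoint of a link in $\xi'\cap A$. Put $N=\sum_{t=1}^TI_t$. Then
\begin{align}
\int_{\be\subset A}4^{|\be|}\rho\rho'\ud\nu&\le\E N\le C,\label{eq:overlap}\\
\int_{\be\subset A,\ \be\notin\cE_D}\rho\rho'\ud\nu&\le CD^{-1/2}\,\E N+\sum_{t>T-D}\E I_t.\label{eq:tail}
\end{align}
\end{lemma}
\begin{proof}
Constants in this proof do not depend on $\lambda$. Let $Z$ be a set satisfying \eqref{eq:growth}. For $s<t$ and $r=\min(t-s,T-t)$, we claim that
\begin{equation}\label{eq:unpredictable}
\P\big[\dist(\eta(t),Z)\le1\ \big|\ \Gamma,\eta|_{[0,s]}\big]\le C(1+r)^{-3/2}.
\end{equation}
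We may assume $r\ge2$. Choose $j$ with $2^{j+1}\le r<2^{j+2}$. One of the tent functions of level $j$ is at least $\frac12$ at $t$. Its support lies in $[s,T]$, so its term is kept and does not affect $\eta|_{[0,s]}$. Given everything except its coefficient, $\eta(t)$ is uniform on a ball of radius of order $r^{3/4}$. By \eqref{eq:growth}, the probability is at most $Cr^{-3(d-1)/4}\le Cr^{-3/2}$. This proves the claim, and the same proof applies with time reversed.

Condition on $\xi'$. By \eqref{eq:unpredictable}, $\sum_{t>s}\E[I_t\mid\Gamma,\eta|_{[0,s]}]\le C_0$ for every $s$. In particular $\E N\le C_0$. Also $4\sum_{e\in\xi'\cap A}p_t(e)\le\theta I_t$, where $\theta=C/\lambda$. Choose $\lambda_+$ so that $\theta\max(1,C_0)\le\frac12$ for $\lambda\ge\lambda_+$. By \eqref{eq:rho} and successive conditioning,
\[
\int_{\be\subset A}4^{|\be|}\rho\rho'\ud\nu\le\sum_{k\ge1}\theta^k\sum_{t_1<\dots<t_k}\E[I_{t_1}\cdots I_{t_k}]\le\sum_{k\ge1}\theta^kC_0^{k-1}\,\E N\le\E N .
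\]

For \eqref{eq:tail}, sets with more than $D$ edges contribute at most $4^{-D}\E N$. Any other $\be\notin\cE_D$ arises only from tuples with a gap $t_{i+1}-t_i>D$. The tuples with $t_k>T-D$ contribute at most $\sum_{t>T-D}\E I_t$, by conditioning in reverse time. For the others, \eqref{eq:unpredictable} replaces the factor $C_0$ at the long gap by $CD^{-1/2}$. Summing over $k$ and the position of that gap completes the proof.
\end{proof}

Until Section \ref{sec:clt} we assume $\lambda\ge\lambda_+$.

\subsubsection{Local limit of a chain}

Let $\rho_t$ be the part of \eqref{eq:rho}, for the class of link $t$, in which the smallest index used is $t$. If all terms of \eqref{eq:wiggle} are kept, the series for the increments still converges. It defines a $\frac1{100}$-Lipschitz process $W^\infty$ with stationary increments and $W^\infty(0)=0$. For $\frac13\le|b|\le2$, consider the infinite chain with skeleton $bt+W^\infty(t)$ and with link $1$ in the class $\pm$. Define $\rho_b^\pm=\frac12\bar\rho_1$ for this chain.

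\begin{lemma}\label{lem:locallimit}
Fix $D$. On $\cE_D$, the functions $\bar\rho_t$ and $\rho_b^\pm$ are bounded by a constant $C_D$. Uniformly over deterministic tracks, as $T\to\infty$,
\[
\sum_{t=1}^T\ \sup_{\cE_D}\big|\bar\rho_t-2\rho_{\Gamma'(t)}^{\pm(t)}\big|=o(T),
\]
where $\pm(t)$ is the class of link $t$ and $\Gamma'$ is the left derivative.
\end{lemma}
\begin{proof}
Fix the skeleton and $\be\in\cE_D$, and integrate one term of \eqref{eq:rho} over translations. The result is a factor depending only on $\be$, bounded by $C_D$, times the volume of an intersection of $2|\be|$ unit balls. The center of each ball is a point of the skeleton minus the endpoint of $\be$ assigned to it. So each term is bounded, and is Lipschitz in the increments of the skeleton. By \eqref{eq:growth}, at most $C_D$ terms with smallest index $t$ are nonzero. This gives the first claim.

Let $\tau$ be large. Suppose $t$ is at distance at least $\tau^5$ from $0$, $T$ and the corner times. The omitted terms of \eqref{eq:wiggle} that affect $[t-1,t+\tau]$ then have $2^j\ge c\tau^5$. So on this interval the increments of $\eta$ differ by at most $C\tau^{-1/4}$ from those of the infinite chain with $b=\Gamma'(t)$.

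Terms using an index above $t+\tau$ vanish for the infinite chain. They vanish for the finite chain unless $|\eta(s)-\eta(t)|\le C_D$ for some $s>t+\tau$. By \eqref{eq:unpredictable}, this happens for some $s\le T-\tau$ with probability at most $C_D\tau^{-1/2}$. By \eqref{eq:growth}, it happens with $s>T-\tau$ for at most $C_D\tau$ values of $t$. The sum in the lemma is therefore at most $C_D(\tau^5+T\tau^{-1/4})$.
\end{proof}

\subsubsection{Closed chains}

Put $F_b=\rho_b^+-\rho_b^-$. A \emph{loop} is a map $\Gamma_0:[0,T_0]\to\R^d$ that traverses a triangle or parallelogram, at a constant speed in $[\frac13,2]$ on each side.

\begin{lemma}\label{lem:loops}
We have $\sup_b\|\rho_b^\pm\|<\infty$ and $\langle F_b,J_i\rangle=b_i$. If $\Gamma_0$ is a loop and $\phi\in C_c^\infty(\R^d)$ is a probability density with $\operatorname{supp}\phi+\Gamma_0([0,T_0])\subset\Omega$, then
\begin{equation}\label{eq:loopprofile}
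g(z)=\int_0^{T_0}\phi(z-\Gamma_0(s))\,F_{\Gamma_0'(s)}\ud s\quad\text{belongs to }\cN .
\end{equation}
\end{lemma}
\begin{proof}
Choose $R'=R+O(1)$ such that $T=R'T_0$ is an even integer. Take the closed chain along $Ra+R'\Gamma_0(t/R')$, where $a$ has density $\phi$. For large $n$ it lies in $Q$. Let $\rho^\pm$ be the correlation functions of its classes.

The point $\eta(t)$ has density at most $CR^{-d}$. So $\E I_t\le CR^{1-d}$ in Lemma \ref{lem:intersect}, applied to two copies of this chain. Hence
\begin{equation}\label{eq:looptight}
R^{d-2}\int(\rho^\pm)^2\ud\nu\le C,\qquad\limsup_nR^{d-2}\int_{\be\notin\cE_D}(\rho^\pm)^2\ud\nu\le CD^{-1/2}.
\end{equation}
With $\rho_t$ referring to the untranslated chain,
\[
\rho^\pm(\be)=R^{-d}\sum_{t\text{ in class }\pm}\int\phi(a/R)\rho_t(\be-a)\ud a .
\]
If $\be\in\cE_D$ and $o(\be)=Rz$, the integrand vanishes unless $a/R=z-\Gamma_0(t/R')+o(1)$. Lemma \ref{lem:locallimit} thus gives, uniformly on $\cE_D$,
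\[
R^{d-1}\rho^\pm(\be)=g^\pm(z)(\be)+o(1),\qquad g^\pm(z)=\int_0^{T_0}\phi(z-\Gamma_0(s))\,\rho^\pm_{\Gamma_0'(s)}\ud s .
\]
Both functions vanish for $z$ outside a bounded set. Let $Z_n^\pm$ be the centered variable with kernel $R^{d/2-1}\rho^\pm$. By \eqref{eq:looptight}, $\|g^\pm\|\le C$ and $Z_n^\pm$ has profile $g^\pm$. Applying this to rotations of one small triangle, at all allowed speeds, and using $\rho_b^\pm\ge0$, we get $\sup_b\|\rho_b^\pm\|<\infty$.

The two classes of a closed chain cover the same points. So $G(\omega_Q\cup\xi^+)=G(\omega_Q\cup\xi^-)$ for every bounded function $G$ of $\cD$. By \eqref{eq:insert}, $\int\widehat G(\rho^+-\rho^-)\ud\nu=0$. Thus $\E[Z_n^+-Z_n^-\mid\cD]=0$, which proves \eqref{eq:loopprofile}. Finally, for the infinite chain, $2\langle\rho_b^\pm,J_i\rangle=\pm\E(z_1-z_0)_i=\pm b_i$.
\end{proof}

\begin{lemma}\label{lem:linear}
There are $\Phi_1,\dots,\Phi_d\in\cI\cap\cL^\perp$ such that $\Pi_\cI F_b=\sum_ib_i\Phi_i$ for all $b$. They satisfy $\langle\Phi_i,J_j\rangle=\delta_{ij}$.
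\end{lemma}
\begin{proof}
Use the macroscopic regime, and let $h\in\cI$. The variables $R^{-d/2}H_Q$ are functions of $\cD$ with constant profile $h$. Since $\cM\perp\cN$, \eqref{eq:loopprofile} gives
\[
\int_0^{T_0}\langle F_{\Gamma_0'(s)},h\rangle\ud s=0
\]
for all small loops, and by scaling for all loops.

A side with vector $u$, traversed in time $t$, contributes $\psi(u)=t\langle F_{u/t},h\rangle$. Changing the speed on one side shows that $\psi(u)$ does not depend on $t$, so $\psi$ is positively homogeneous. Parallelograms with one side shrinking to zero show that $\psi$ is odd. Triangles then show that it is additive. So $b\mapsto\Pi_\cI F_b$ is the restriction of a linear map, which defines the $\Phi_i$. The identity $\langle\Phi_i,J_j\rangle=\delta_{ij}$ follows from Lemma \ref{lem:loops} and $J_j\in\cI$.

Since $L^2(\Omega;\cL)\subset\cM$, the function in \eqref{eq:loopprofile} takes values in $\cL^\perp$. If $\phi$ is concentrated near $0$, its value near the midpoint of a side with velocity $b$ is a positive multiple of $F_b$. So $F_b\perp\cL$. As $\cL\subset\cI$, also $\Phi_i\perp\cL$.
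\end{proof}

\subsection{Classification of invariant sums}

\begin{proposition}\label{prop:class}
If $h\in\cI$ is orthogonal to every $F_b$, then $h\in\cL$.
\end{proposition}

Fix such an $h$; constants in this subsection may depend on it. Let $R$ be large, let $\ell$ be uniform on $[R,2R]$, and put $B=B(0,\ell)$ and $B^*=B(0,12R)$. We use the notation of Section \ref{sec:replicas}, and include $\ell$ in $\cD_B$ and $\cU$. By Lemma \ref{lem:criterion}, it suffices to prove
\begin{equation}\label{eq:goal}
\E\big(H_B(M)-H_B(M')\big)^2=o(R^d),
\end{equation}
where the expectation includes the average over $\ell$.

\subsubsection{Regularity of the alternating paths}

Let $a_\gamma,a'_\gamma$ be the radial projections of $x_\gamma,x'_\gamma$ onto the sphere of radius $\ell+2$. Let $r_\gamma$ be one plus their geodesic distance, so that $1\le r_\gamma\le7R$. For $\alpha\ge1$, let $\cG\in\cU$ be the event that:
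\begin{enumerate}[(G1)]
\item every endpoint $x$ of a path has $m(x)\ge R^{-d-1}$;
\item for every $z\in\R^d$ and every power of two $s\in[1,12R]$,
\[
\#\big\{\gamma:r_\gamma\ge s/5,\ \{a_\gamma,a'_\gamma\}\cap B(z,100s)\ne\varnothing\big\}\le\alpha\,s^{d-2}(R/s)^{1/2}.
\]
\end{enumerate}

Let $x\in B$ have depth $t=\ell-|x|$. For every $\eps\in(0,1)$, Assumption \ref{ass} gives $m(x)\le C_\eps e^{-(1-\eps)V(t)}$ and $V(t+3)\le(1+\eps)V(t)+C_\eps$. If $m(x)\ge R^{-d-1}$, then $V(t)\le C\log R$. Taking $\eps$ small, we get
\begin{equation}\label{eq:depth}
t\le C\log R,\qquad m(x)\le CR^{1/8}q(z-x)\quad\text{whenever }|z-x|\le t+3 .
\end{equation}

\begin{lemma}\label{lem:good}
$\limsup_{R\to\infty}\P[\cG^c]\le C/\alpha$.
\end{lemma}
\begin{proof}
Condition on $\ell$. A first-moment bound on the monomers of $M$ and $M'$ shows that (G1) fails with probability $O(1/R)$.

Suppose (G1) holds. For $s\le\log^2R$, the count in (G2) is at most the number of points of $\cD_B$ in a ball of radius $C\log^2R$. With probability tending to one, every such ball contains at most $R^{1/4}$ points, which suffices.

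For $s>\log^2R$, each path counted in (G2) has $|x_\gamma-x'_\gamma|\ge s/10$ and an endpoint in $B(z,101s)$. Cover $B$ by at most $C(R/s)^d$ balls of radius $s/40$, so that each $B(z,101s)$ meets boundedly many of them. Fix one covering ball. Let $N$ count the paths with an endpoint in it and with $|x_\gamma-x'_\gamma|\ge s/10$.

Choose a $C/s$-Lipschitz function $f$ with values in $[0,1]$ that equals $1$ on this ball and $0$ outside its double. Then $N$ is at most the left side of \eqref{eq:switch}. Since $M$ is Poisson, every cumulant of $Z_f(M)$ of order at least two is bounded in absolute value by
\[
\int(f(y)-f(x))^2\ud\mu\le Cs^{d-2}.
\]
Jensen's inequality now gives $\E N^p\le C_ps^{p(d-2)}$. With $p=2d+2$,
\[
\P\big[N>c\alpha s^{d-2}(R/s)^{1/2}\big]\le C\alpha^{-1}(s/R)^{d+1}.
\]
Sum over the covering balls and over $s$.
\end{proof}

\subsubsection{Closing the paths outside the ball}

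For a path $\gamma$, write $r=r_\gamma$ and construct a track from $a_\gamma$ to $a'_\gamma$ as follows. Move radially outward by $r$. Follow four equal chords inscribed in a shortest arc on the sphere of radius $\ell+2+r$. Then move radially inward. This curve has length between $2r$ and $7r$, and the chords stay outside the sphere of radius $\ell+2+r/2$.

Traverse it at constant speed in an integer time $T$ that exceeds its length by at most $2$. The speed is in $[\frac12,1]$, and $T\le9r$. Choose the parity of $T$ so that $z_0$ and $z_T$ can have types opposite to those of $x_\gamma$ and $x'_\gamma$. Finally, add $\zeta t_*/100$, where $t_*=\min(t,T-t)$ and $\zeta$ is an independent uniform point of the unit ball.

Before the two perturbations, the curve lies at least $t_*/9$ outside the sphere of radius $\ell+2$. The chain along this track therefore satisfies
\begin{equation}\label{eq:geometry}
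1+\frac{t_*}{12}\le|z_t|-\ell\le3+1.1\,r,\qquad\dist(z_t,\{a_\gamma,a'_\gamma\})\le2t_*+1 .
\end{equation}
In particular it lies in $B^*\setminus B$.

Add the two \emph{end links}, joining $x_\gamma$ to $z_0$ and $x'_\gamma$ to $z_T$. Together with $\gamma$ and the chain they form an even cycle. Let $\xi_\gamma(M)$ be the set of new links that completes $M\cap\gamma$ to a perfect matching of this cycle. It consists of one class of the chain, whose correlation function we call $\rho_\gamma$, and the end links at those endpoints that are monomers of $M$. By construction,
\begin{equation}\label{eq:same}
\cD\big(M\cup\xi_\gamma(M)\big)=\cD\big(M^\gamma\cup\xi_\gamma(M^\gamma)\big).
\end{equation}

Define the height of an edge by $\hgt(x,y)=\max(|x|,|y|)-\ell$, and put $\hgt(\be)=\min_{e\in\be}\hgt(e)$. Call an edge \emph{outer} if it lies in $B^*\times B^*$ and has positive height. All new links are outer, and the end links have height at most $3$. In the rest of this subsection, $\be$ ranges over sets of outer edges.

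Since $h\in\cI$, we may take a version of $H=H_{B^*}$ that depends only on the covered points. Let $\omega^{o}$ be an independent Poisson process of outer edges, and set
\[
g_\be(M)=\E_{\omega^o}D_\be H(M\cup\omega^o),\qquad\Psi_\gamma(M)=\E_{\mathrm{chain}}\sum_{\varnothing\ne\be\subset\xi_\gamma(M)}g_\be(M).
\]
By \eqref{eq:same} and \eqref{eq:insert}, almost surely on $\cG$,
\begin{equation}\label{eq:transfer}
H_B(M)-H_B(M^\gamma)=\Psi_\gamma(M^\gamma)-\Psi_\gamma(M).
\end{equation}
The exceptional sets in \eqref{eq:insert} cause no difficulty. The points of $\xi_\gamma(M)$ in $B$ are monomers, which are Poisson and independent of $M$, and its other points have conditional densities. Absolute convergence follows from the bounds below.

\subsubsection{Estimates for the outer kernels}

As a function of $M$, the variable $g_\be$ has mean $h(\be)$ and kernel $\bff\mapsto h(\be\cup\bff)$ on sets $\bff\subset B^2$.

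\begin{lemma}\label{lem:outer}
For all $s>0$, and for fixed $\delta>0$,
\begin{align}
\E\int_{\hgt(\be)\le s}2^{-|\be|}g_\be(M)^2\ud\nu&\le CsR^{d-1},\label{eq:near}\\
\E\int_{\hgt(\be)\ge\delta R}\big(g_\be(M)-h(\be)\big)^2\ud\nu&=o(R^d).\label{eq:far}
\end{align}
\end{lemma}
\begin{proof}
By the isometry, each left side is a weighted integral of $h^2$ over sets of edges in $B^*\times B^*$, in which $\be$ is the outer part of the set. For a fixed such set, list the values $\max(|x|,|y|)$ of its edges as $r_1\ge r_2\ge\cdots$. If its outer part has $k$ edges and height at most $s$, then $\ell\in[r_k-s,r_k]$. So its weight in \eqref{eq:near} is at most $\sum_{k\ge1}2^{-k}s/R=s/R$. Since $\E H^2\le CR^d$, this proves \eqref{eq:near}.

Only sets of diameter at least $\delta R$ contribute to \eqref{eq:far}. Their contribution is at most $|B^*|\,\|h\1\{\operatorname{diam}\ge\delta R\}\|^2=o(R^d)$.
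\end{proof}

For a power of two $s\in[1,12R]$, let $\cS_s=\{\be:s\le\hgt(\be)<2s\}$.

\begin{lemma}\label{lem:gram}
For any paths $\gamma,\gamma'$, possibly equal, and either class of each chain,
\begin{equation}\label{eq:entry}
\int_{\hgt(\be)\ge s}4^{|\be|}\rho_\gamma\rho_{\gamma'}\ud\nu\le Cs^{2-d}.
\end{equation}
On $\cG$, for every function $g$,
\begin{equation}\label{eq:bessel}
\sum_\gamma\Big(\int_{\cS_s}\rho_\gamma g\ud\nu\Big)^2\le C\alpha\,(R/s)^{1/2}\int_{\cS_s}4^{-|\be|}g^2\ud\nu .
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:intersect} with $A=\{\hgt\ge s\}$. By \eqref{eq:geometry}, $I_t=0$ unless $1+t_*\ge cs$. Averaging over $\zeta$ and using \eqref{eq:growth} gives $\E I_t\le C(1+t_*)^{1-d}$. Summing over $t$ proves \eqref{eq:entry}.

Suppose $\rho_\gamma(\be)\rho_{\gamma'}(\be)>0$ for some $\be\in\cS_s$. Apply \eqref{eq:geometry} to the lowest edge of $\be$. It shows that $r_{\gamma'}\ge s/5$, and that a vertex of this edge is within $49s$ of an end of each track. By (G2), for each $\gamma$ there are at most $2\alpha s^{d-2}(R/s)^{1/2}$ such paths $\gamma'$.

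The Gram matrix of the functions $2^{|\be|}\rho_\gamma\1_{\cS_s}$ thus has nonnegative entries and row sums at most $C\alpha(R/s)^{1/2}$. This bounds its operator norm, and \eqref{eq:bessel} follows.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:class}}

\begin{proof}
Fix $\alpha\ge1$ and $\delta\in(0,1)$, and let $s_0$ be the power of two in $[\delta R,2\delta R)$. Write $\Psi=\Psi^{\rm end}+\Psi^{\rm near}+\Psi^{\rm far}+\Psi^{\rm mean}$, where $\Psi^{\rm end}$ collects the sets containing an end link, and
\[
\Psi_\gamma^{\rm near}=\int_{\hgt<s_0}\rho_\gamma g_\be\ud\nu,\qquad
\Psi_\gamma^{\rm far}=\int_{\hgt\ge s_0}\rho_\gamma(g_\be-h)\ud\nu,\qquad
\Psi_\gamma^{\rm mean}=\int_{\hgt\ge s_0}\rho_\gamma h\ud\nu .
\]
Put $\|\Psi\|_*^2=\E[\1_\cG\sum_\gamma\Psi_\gamma(M)^2]$.

\emph{The near and far terms.} By \eqref{eq:bessel}, \eqref{eq:near} and the triangle inequality, summing over powers of two,
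\[
\|\Psi^{\rm near}\|_*\le\sum_{s<s_0}\big(C\alpha(R/s)^{1/2}sR^{d-1}\big)^{1/2}\le C\alpha^{1/2}\delta^{1/4}R^{d/2}.
\]
There are boundedly many scales $s\ge s_0$. So \eqref{eq:bessel} and \eqref{eq:far} give $\|\Psi^{\rm far}\|_*=o(R^{d/2})$.

\emph{The end terms.} The end links in $\xi_\gamma(M)$ are independent of its other links, because the ends of the skeleton are fixed and no vertex is shared. Let $\ba$ be one of the at most three nonempty sets of these end links. By Cauchy--Schwarz and \eqref{eq:overlap}, the squared contribution of the sets whose end links are exactly $\ba$ is at most
\[
C\,\E_{\mathrm{chain}}\Big[g_\ba(M)^2+\int4^{-|\be|}g_{\ba\cup\be}(M)^2\ud\nu(\be)\Big].
\]
The law of an end link depends only on its monomer, and distinct paths have distinct endpoints. So we may bound the sum over $\gamma$ by a sum over all monomers, and pairs of monomers, with $m\ge R^{-d-1}$. These monomers are Poisson and independent of $M$. By \eqref{eq:depth}, their end links have intensity at most $CR^{1/8}\mu$. The Mecke formula and \eqref{eq:near} give
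\[
\|\Psi^{\rm end}\|_*^2\le CR^{1/4}\,\E\int_{\hgt(\be)\le3}|\be|^2\,4^{-|\be|}g_\be(M)^2\ud\nu\le CR^{d-3/4}.
\]

\emph{The mean term.} Switching $\gamma$ exchanges the two classes of its chain. It therefore changes $\Psi^{\rm mean}_\gamma$ by $\pm\varphi_\gamma$, where
\[
\varphi_\gamma=\int_{\hgt\ge s_0}(\rho_\gamma^+-\rho_\gamma^-)h\ud\nu .
\]
We claim that $\varphi_\gamma=o(R)$, uniformly in $\ell$ and the endpoints. Given $\eps>0$, write $h=h_1+h_2$, where $h_1$ is bounded and supported on some $\cE_D$, and $\|h_2\|\le\eps$. By \eqref{eq:entry} and Cauchy--Schwarz, $h_2$ contributes at most $Cs_0^{1-d/2}\eps R^{d/2}\le C_\delta\eps R$.

For $h_1$, condition on $\zeta$, so that the track $\Gamma$ is deterministic. Recall that $|W|\le CR^{3/4}$. For large $R$,
\[
\int_{\hgt\ge s_0}\rho_th_1\ud\nu=
\begin{cases}\langle\bar\rho_t,h_1\rangle&\text{if }|\Gamma(t)|>\ell+s_0+CR^{3/4},\\ 0&\text{if }|\Gamma(t)|<\ell+s_0-CR^{3/4}.\end{cases}
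\]
A line meets the intermediate shell in length $O(R^{7/8})$, and each of the corresponding indices contributes a bounded amount. The indices in the first case form boundedly many intervals on which $\Gamma'$ is constant and the classes alternate. By Lemma \ref{lem:locallimit}, the contribution of $h_1$ is $\sum_t\langle F_{\Gamma'(t)},h_1\rangle+o(R)$, with the sum over these indices. Since $h\perp F_b$, we have $|\langle F_b,h_1\rangle|=|\langle F_b,h_2\rangle|\le C\eps$. This proves the claim.

If $\varphi_\gamma\ne0$, then $r_\gamma\ge s_0/5$. On $\cG$ there are at most $C_\delta\alpha R^{d-2}$ such paths. Hence $\1_\cG\sum_\gamma\varphi_\gamma^2=o(R^d)$ uniformly.

\emph{Conclusion.} Given $\cU$, the variable $H_B(M)$ is a function of independent fair bits, one for each component. It does not depend on the bits of the cycles, because $h\in\cI$. Also $M$, $M'$ and each $M^\gamma$ have the same conditional law. The Efron--Stein inequality gives
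\[
\E\big[(H_B(M)-H_B(M'))^2\mid\cU\big]\le4\Var(H_B(M)\mid\cU)\le\sum_\gamma\E\big[(H_B(M)-H_B(M^\gamma))^2\mid\cU\big].
\]
By \eqref{eq:transfer} and the bounds above,
\[
\E\big[\1_\cG(H_B(M)-H_B(M'))^2\big]\le\big(C\alpha\delta^{1/2}+o(1)\big)R^d .
\]
As $\delta$ is arbitrary, the left side is $o(R^d)$ for each fixed $\alpha$.

It remains to treat $\cG^c$. We show that $R^{-d}H_B^2$ is uniformly integrable. Write $h=h_1+h_2$ as before. The part of $H_B$ coming from $h_2$ has second moment at most $C\eps^2R^d$. Split the kernel of the other part according to the unit cube containing $o(\be)$. This writes it as a sum of $O(R^d)$ centered variables with bounded range of dependence. Each is bounded by a fixed polynomial in a Poisson variable of bounded mean. The sum therefore has fourth moment $O(R^{2d})$, which proves uniform integrability. Lemma \ref{lem:good} now gives \eqref{eq:goal} on letting $\alpha\to\infty$.
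\end{proof}

\subsection{Posterior variance and proof of Theorem \ref{thm:transition}(a)}

\begin{proposition}\label{prop:variance}
For $\lambda\ge\lambda_+$ we have $\kappa>0$ and $\Phi_i=K_i/\kappa$. In the Poisson model,
\[
\E\Var(\sJ_n(v)\mid\cD)\longrightarrow\kappa\|\cP v\|_2^2 .
\]
\end{proposition}
\begin{proof}
By Lemma \ref{lem:linear} and Proposition \ref{prop:class}, $\cI=\cL\oplus\spn(\Phi_1,\dots,\Phi_d)$. The $K_i$ lie in the second summand and satisfy $\langle\Phi_i,K_j\rangle=\delta_{ij}$ and $\langle K_i,K_j\rangle=\kappa\delta_{ij}$. Hence $\kappa>0$ and $\Phi_i=K_i/\kappa$. This also proves \eqref{eq:key}.

Since $L^2(\Omega;\cI^\perp)\subset\cN$, we may apply $\Pi_\cI$ pointwise in \eqref{eq:loopprofile}. This gives $w\cdot K\in\cN$ for every field
\[
w(z)=\int_0^{T_0}\phi(z-\Gamma_0(s))\,\Gamma_0'(s)\ud s .
\]
If a field is orthogonal to all such $w$, its mollifications have zero circulation around small triangles, so it is curl-free. The closed span of these $w$ therefore contains the range of $\cP$, and $\cP v\cdot K\in\cN$.

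By Lemma \ref{lem:profiles}, the rest of $v\cdot J$ lies in $\cM$. So $\sJ_n(v)-\E[\sJ_n(v)\mid\cD]$ has profile $\cP v\cdot K$, whose squared norm is $\kappa\|\cP v\|_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}(a)]
By Lemmas \ref{lem:monotone} and \ref{lem:low} and Proposition \ref{prop:variance}, only continuity and the limit remain.

Let $b$ be the first coordinate vector. Then $1/\kappa=\|\Phi_1\|^2=\inf\|F_b-\sum_j[f_j]\|^2$, over finite families of locally null functions. Use the identification of $\cH_\lambda$ with $\cH_1$ from Lemma \ref{lem:monotone}. Each $[f_j]$ is continuous in $\lambda$. So is $F_b$ on $[\lambda_+,\infty)$, since $F_b(\be)$ is proportional to $\lambda^{-|\be|}$ and has finite norm at $\lambda_+$. Thus $1/\kappa$ is upper semicontinuous there. Since $\kappa$ is too, $\kappa$ is continuous.

Let $K^\lambda$ denote $K_1$ at intensity $\lambda$, and view it in $\cH_{\lambda_+}$. We have $K^\lambda-J_1\in\cL_{\lambda_+}$ and
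\[
\|K^\lambda\|^2_{\lambda_+}\le\lambda_+\kappa(\lambda)/\lambda\le\lambda_+\sigma^2.
\]
The part of $K^\lambda$ on $\{|\be|\ge2\}$ has squared norm $O(1/\lambda)$. So any weak limit as $\lambda\to\infty$ has the form $J_1+g$, where $g\in\cL_{\lambda_+}\subset\cI_{\lambda_+}$ is supported on single edges.

Write $g$ as a function of $y-x$. Invariance under rematching two edges gives $g(y-x)+g(y'-x')=g(y'-x)+g(y-x')$ almost everywhere, so $g(u)=c_0+c_1\cdot u$. Then $0=\langle g,F_b\rangle=c_1\cdot b$ for all $b$, so $g$ is constant. Hence $\|J_1+g\|_{\lambda_+}^2\ge\lambda_+\sigma^2$. By weak lower semicontinuity of the norm, $\kappa(\lambda)/\lambda\to\sigma^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gauss}}\label{sec:clt}

Let $S=\sum_es(e)$ be $\sJ_n(v)$ with the edges longer than $R^{1/2}$ omitted. Then $\E(S-\sJ_n(v))^2\to0$, both in the Poisson model and for fixed $n$. Also $\|s\|_\infty\to0$ and $\int s^2\ud\mu\le C$. Put $k=\kappa(\lambda)\|\cP v\|_2^2$.

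We use the following monotonicity. If independent edges are added to a model, then $\E\Var(S\mid\cD)$ cannot decrease. Indeed, revealing the added edges can only lower this quantity, and it returns us to the original model.

\subsubsection{The Poisson model}

\begin{lemma}\label{lem:poissonclt}
If $\lambda>\lambda_+$, then for $|t|\le1$,
\[
\log\E\big[e^{t(S-\E[S\mid\cD])}\mid\cD\big]\longrightarrow kt^2/2\quad\text{in }L^1.
\]
\end{lemma}
\begin{proof}
Let $\P_t$ be the law of the Poisson process with intensity $e^{ts}\mu$, so that $\mathrm d\P_t/\mathrm d\P=e^{tS}/\E e^{tS}$. All estimates below are uniform in $|t|\le1$. We have
\begin{equation}\label{eq:contiguous}
\E_t\Big(\frac{\mathrm d\P}{\mathrm d\P_t}\Big)^2=\exp\int(2\cosh(ts)-2)\ud\mu\le C .
\end{equation}
Since $e^{ts}\to1$ uniformly, monotonicity, Proposition \ref{prop:variance} and continuity of $\kappa$ give
\begin{equation}\label{eq:tiltlower}
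\E_t\Var_t(S\mid\cD)\ge k-o(1).
\end{equation}

Fix $\eps>0$. By the proof of Lemma \ref{lem:profiles}, there are a variable $G_0$ of the form \eqref{eq:gradsum} and a finite sum $Z$ of variables \eqref{eq:localsum}, built from local statistics, such that
\[
\Var(S-G_0-Z)\le k+\eps+o(1).
\]
We check that this variance changes by $o(1)$ under $\P_t$. The law of the edges with an endpoint in one or two balls of fixed radius changes by $o(1)$ in total variation, uniformly in the positions of the balls. Write $S-G_0=\sum_es'(e)$, and consider the three terms of the variance.
\begin{itemize}
\item $\Var_t(S-G_0)=\int s'^2e^{ts}\ud\mu$ changes by $o(1)$.
\item $\Cov_t(S-G_0,Z)=\int s'(e)\,\E_t[D_eZ]\,e^{ts}\ud\mu$. Here $\int|s'|\ud\mu\le CR^{d/2}$, while $\E_tD_eZ$ is $O(R^{-d/2})$ and changes by $o(R^{-d/2})$.
\item The covariance of two local statistics translated by $a$ and $a'$ changes by $o(1)$. It is at most $Ce^{-c|a-a'|}$, since they are dependent only through edges that meet both balls. So $\Var_tZ$ changes by $o(1)$.
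\end{itemize}

The variable $G_0+\E[Z\mid\omega_Q]$ is a function of $\cD$. The tilt does not affect edges outside $Q^2$, so replacing $Z$ by $\E[Z\mid\omega_Q]$ does not increase the variance under $\P_t$. Letting $\eps\to0$ slowly, we obtain functions $G=G_n$ of $\cD$, not depending on $t$, with $\Var_t(S-G)\le k+o(1)$.

Put $m_t=\E_t[S\mid\cD]$. Since $\Var_t(S-G)=\E_t\Var_t(S\mid\cD)+\Var_t(m_t-G)$, \eqref{eq:tiltlower} implies
\[
\E_t\Var_t(S\mid\cD)\to k,\qquad\Var_t(m_t-G)\to0 .
\]
The function $c(t)=\E_t[S-G]=\E_t[m_t-G]$ therefore satisfies
\[
c'(t)=\Cov_t(S-G,S)=\E_t\Var_t(S\mid\cD)+\Cov_t(m_t-G,S)\longrightarrow k .
\]
By \eqref{eq:contiguous} and Cauchy--Schwarz, $\E|m_t-G-c(t)|\to0$. Hence $\E|m_t-m_0-kt|\to0$. The lemma follows from $\log\E[e^{tS}\mid\cD]=\int_0^tm_u\ud u$.
\end{proof}

By the continuity theorem for moment generating functions, applied along almost surely convergent subsequences, the conditional law of $S-\E[S\mid\cD]$ converges weakly in probability to $N(0,k)$.

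\subsubsection{Fixed sample size}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Take an infinite sequence of independent pairs from the model, and let $\mathcal V(j)$ be the expected posterior variance of $S$ for the first $j$ pairs. It is non-decreasing in $j$ and at most $Cj/n$. For $\lambda'<\lambda<\lambda''$, the Poisson models with these intensities consist of the first $N'$ and $N''$ pairs, where $N',N''$ are Poisson and $\P[N'\le n\le N'']\ge1-Ce^{-cn}$.

Lemma \ref{lem:profiles} gives $\limsup\mathcal V(n)\le\kappa(\lambda'')\|\cP v\|_2^2$. By upper semicontinuity, $\limsup\mathcal V(n)\le k$. This proves the last assertion of the theorem, and the whole theorem for $\lambda<\lambda_c$.

Now let $\lambda>\lambda'>\lambda_+$ and $k'=\kappa(\lambda')\|\cP v\|_2^2$. Proposition \ref{prop:variance} gives $\liminf\mathcal V(n)\ge k'$, so $\mathcal V(n)\to k$ by continuity.

Let $\cD$ now denote the two unordered point sets of the first $n$ pairs. Let $\cD'$ consist of $N'\wedge n$, the point sets of the first $N'\wedge n$ pairs, and the remaining pairs up to the $n$th. Then $\cD'$ determines $\cD$. By Lemma \ref{lem:poissonclt}, the conditional law of $S-\E[S\mid\cD']$ given $\cD'$ converges to $N(0,k')$. Moreover $\E(\E[S\mid\cD']-\E[S\mid\cD])^2\to k-k'$. Thus
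\[
\limsup_n\E\Big|\E\big[e^{\mathrm i(S-\E[S\mid\cD])}\mid\cD\big]-e^{-k'/2}\Big|\le\sqrt{k-k'} .
\]
Letting $\lambda'\uparrow\lambda$ proves \eqref{eq:clt}.

Applied to all multiples of $v$, \eqref{eq:clt} implies $\Var(S\mid\cD)\ge k-o(1)$ in probability. Since its expectation tends to $k$, the conditional variance converges to $k$ in $L^1$. Polarization gives \eqref{eq:cov}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:transition}(c) and Corollaries \ref{cor:local} and \ref{cor:fisher}}

Let $\lambda>\lambda_+$. By \eqref{eq:dipole}, we can choose smooth fields $v,w$ with $\langle v,\cP w\rangle>0$ on $\R^d$, supported in unit balls whose centers are at distance $6$. There are $C,c>0$ such that, at any scale $R$ and center $a\in Q_n$,
\begin{equation}\label{eq:window}
\E\Cov(\sJ_n(v),\sJ_n(w)\mid X,Y)\ge c\qquad\text{if }R\ge C\text{ and }\dist(a,\partial Q_n)\ge CR .
\end{equation}
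Otherwise a sequence of counterexamples would contradict \eqref{eq:cov} in the mesoscopic regime. If $L/R$ is large enough, there are at least $cn/R^d$ such centers for which the translated supports are disjoint.

\begin{proof}[Proof of Theorem \ref{thm:transition}(c)]
Take $R=r/3$. The left side of \eqref{eq:window} is at most
\[
CR^{-d}\,\E\sum_{i,j}\|\Cov(Y_{\pi(i)},Y_{\pi(j)}\mid X,Y)\|_{\mathrm{op}},
\]
with the sum over $X_i$ and $X_j$ in the rescaled supports of $v$ and $w$. These pairs satisfy $r<|X_i-X_j|\le3r$. Summing over the centers gives $\cC_n(r)\ge c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
We may assume that the mean squared error is finite. Take $R=r$ and a center as in \eqref{eq:window}. Put $v_i=v((X_i-a)/R)$ and $m_i=\E[Y_{\pi(i)}\mid X,Y]$. Let $S'$ be $\sJ_n(w)$ evaluated at $\pi^*$, with pairs longer than $R$ omitted. Its $L^2$ distance from the untruncated flow tends to zero as $R\to\infty$. So for large $R$, \eqref{eq:window} gives
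\[
\E\Big[S'\,R^{-d/2}\sum_iv_i\cdot(Y_{\pi^*(i)}-m_i)\Big]\ge c .
\]
With $\widehat m_i$ in place of $m_i$, this expectation is zero. To see this, replace each pair $(x,y)$ counted in $S'$ by $(x,2x-y)$. This preserves the law of the sample and changes the sign of $S'$. It changes neither $Y_{\pi^*(i)}$ nor $\widehat m_i$ when $v_i\ne0$.

Subtract the two expectations and apply Cauchy--Schwarz. Since $\E[S'^2\sum_i|v_i|^2]\le CR^d$, we obtain $\E\sum_{i:v_i\ne0}|\widehat m_i-m_i|^2\ge c$. Summing over the centers completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fisher}]
The score of the labeled sample at $t=0$ is $\sJ_n(v)-\E\sJ_n(v)$, evaluated at $\pi^*$. The score of $(X,Y)$ is its conditional expectation. The Fisher information is therefore $\Var\sJ_n(v)-\E\Var(\sJ_n(v)\mid X,Y)$. The first term tends to $\lambda\sigma^2\|v\|_2^2$, and Theorem \ref{thm:gauss} gives the limit of the second.
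\end{proof}

\end{document}
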